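\documentclass[12pt]{article}
\usepackage{amssymb, latexsym, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{dfn}{Definition}[section]
\newenvironment{proof}{\noindent {\em Proof.}}{\hfill $\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\cD}{\overline{\mathcal D}}
\newcommand{\Ho}{\mathcal H}
\newcommand{\tf}{\tilde f}

\begin{document}
\title{Deforming Area Preserving Homeomorphisms of Surfaces by Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f:\Sigma_1\rightarrow\Sigma_2$ be an area preserving homeomorphism
between closed surfaces of constant curvature. No regularity beyond
continuity is assumed. We prove that there is exactly one mean curvature
flow of graphs of area preserving diffeomorphisms with initial value $f$.
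It exists for all time, depends continuously on $f$ in the uniform
topology, and converges to a minimal Lagrangian graph. The same holds for
arbitrary metrics evolving by the normalized Ricci flow. Existence follows
from a two-point gradient estimate, and uniqueness from the monotonicity
of the Floer theoretic spectral distance between two solutions. In
particular, the flow retracts the group of orientation and area preserving
homeomorphisms of $S^2$ onto $SO(3)$.
\end{abstract}

\section{Introduction}

In codimension one, the mean curvature flow turns a continuous graph into
a smooth one at once, by the interior estimates of Ecker and Huisken
\cite{eh2}. Over a compact base the comparison principle then shows that
the solution is unique. Neither tool is generally available in higher
codimension. This article supplies substitutes for both in the case of
area preserving maps of surfaces.

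Wang \cite{w1} proved that the graph of an area preserving diffeomorphism
between closed surfaces of the same constant curvature flows for all time
through such graphs. Smooth convergence to a minimal Lagrangian graph was
obtained in \cite{w1} for spheres, by Smoczyk \cite{sm} in non-positive
curvature under an angle condition, and in general in \cite{w4}. Recently
P.-H. Lee \cite{lee} removed the curvature assumption by letting the
metrics evolve. Higher dimensional versions, under conditions on the
tangent planes, are in \cite{mw} and \cite{lw}. All these results start
from a smooth map, and their estimates depend on its derivative.

We work in the setting of \cite{lee}. Let $(\Sigma_1,g_1)$ and
$(\Sigma_2,g_2)$ be closed connected oriented Riemannian surfaces of the
same genus and area. Denote by $\omega_i$ the area forms, by $K_i$ the
Gauss curvatures, and by $c$ their common average. The metrics evolve by
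\begin{equation}\label{ricci}
\partial_t g_i=(c-K_i)g_i .
\end{equation}
Metrics of constant curvature do not move, and this is the case treated in
\cite{w1}.

\begin{dfn}
A solution on an interval $I\subset[0,\infty)$ is a smooth family of
diffeomorphisms $f_t:\Sigma_1\rightarrow\Sigma_2$, $t\in I$, such that
$f_t^*\omega_2(t)=\omega_1(t)$ and the graphs $\Gamma_t$ move by mean
curvature in $M=\Sigma_1\times\Sigma_2$ with the metric
$g_1(t)\oplus g_2(t)$.
\end{dfn}

Let $\D$ be the space of diffeomorphisms with
$f^*\omega_2(0)=\omega_1(0)$. The known result, which we shall use, is the
following. The preprint \cite{lee} is needed only when the curvature is
not constant.

\begin{thm}[\cite{w1,w4,lee}]\label{smooth}
Every $f\in\D$ is the initial value of a solution on $[0,\infty)$. As
$t\rightarrow\infty$, the metrics converge to metrics of constant
curvature, and $f_t$ converges smoothly to a diffeomorphism whose graph is
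minimal and Lagrangian for these metrics.
\end{thm}

Let $\cD$ be the closure of $\D$ in $C^0(\Sigma_1,\Sigma_2)$. It contains
the space $\Ho$ of all homeomorphisms that preserve orientation and area,
by the approximation theorem of Oh \cite{oh2} and Sikorav \cite{sik}; see
also \cite{mu}. Our main theorem replaces $\D$ by $\cD$.

\vskip 10pt \noindent {\bf Theorem A} {\it Let $f\in\cD$; for instance,
let $f$ be any orientation and area preserving homeomorphism.
\begin{enumerate}
\item There is a solution $f_t$ on $(0,\infty)$ that tends to $f$
uniformly as $t\rightarrow0$. As $t\rightarrow\infty$ it converges
smoothly to a diffeomorphism with minimal Lagrangian graph.
\item Any solution on an interval $(0,T)$ that tends to $f$ uniformly as
$t\rightarrow 0$ coincides with $f_t$.
\item With $f_0=f$, the map $(f,t)\mapsto f_t$ is continuous from
$\cD\times[0,\infty)$ to $C^0$, and from $\cD\times(0,\infty)$ to
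$C^\infty$.
\end{enumerate}}
\vskip 10pt

The class $\cD$ cannot be enlarged. Indeed, after composing with Moser
isotopies to correct the area forms, one sees that the uniform limit at
$t=0$ of any solution lies in $\cD$. Notice that the graph of $f$ is not
assumed to have finite area.

Existence rests on a gradient estimate that involves only the modulus of
continuity. For a continuous map $f$ and $\delta>0$, let $L_f(\delta)$ be
the least $L\geq1$ such that, in the initial metrics,
\[
d(f(x),f(x'))\leq\delta+L\,d(x,x')\quad\mbox{for all }x,x'\in\Sigma_1 .
\]
It is finite by uniform continuity. As a function of $\delta$ it is
non-increasing and convex, hence continuous. We write $|df|$ for the
operator norm.

\vskip 10pt \noindent {\bf Theorem B} {\it There are $c_0,\delta_0>0$,
depending only on the initial metrics, such that the solution with initial
value $f\in\cD$ satisfies
\[
\sup_{\Sigma_1}|df_t|\leq 32000\,L_f(\sqrt t/12)
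\quad\mbox{for }\ 0<t<T_f:=c_0L_f(\delta_0)^{-2}.
\]}
\vskip 10pt

If $f$ is H\"older continuous with exponent $\alpha$, this gives
$|df_t|\leq Ct^{-(1-\alpha)/(2\alpha)}$. We show in \S 3 that the rate is
sharp.

Uniqueness rests on the following comparison of two solutions. Here
$\|\cdot\|_\gamma$ is the spectral norm of Schwarz \cite{sc} and Oh
\cite{oh1}, recalled in \S 4.

\vskip 10pt \noindent {\bf Theorem C} {\it Let $f_t$ and $\tf_t$ be
solutions on $I$, and let $\phi_t=f_t\circ\tf_t^{-1}$. If $\phi_t$ is a
Hamiltonian diffeomorphism of $(\Sigma_2,\omega_2(t))$ for one $t\in I$,
then it is so for all $t\in I$, and $e^{-ct}\|\phi_t\|_\gamma$ is
non-increasing.}
\vskip 10pt

Theorem A carries the topological application of \cite{w1} over to
homeomorphisms. We give $\D$ the smooth topology, and $\Ho$ and $\cD$ the
uniform one.

\vskip 10pt \noindent {\bf Corollary A} {\it Suppose the curvature is
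constant. The time one map of the flow is a homotopy inverse to each of
the inclusions $\D\subset\Ho$ and $\D\subset\cD$. On the round sphere, the
flow for $0\leq t\leq\infty$ is a strong deformation retraction of $\Ho$
onto $SO(3)$. It commutes with inversion and with left and right
multiplication by rotations.}
\vskip 10pt

The homotopy type of $\Ho$ is classical, see \cite{fa}. The point of the
corollary is that a single canonical deformation smooths all
homeomorphisms simultaneously.

Rough initial data in higher codimension have been treated under a small
local Lipschitz norm by Wang \cite{w2} and Koch and Lamm \cite{kl}, and for
Lagrangian graphs under Hessian bounds or convexity of the potential by
Chau, Chen, He and Yuan \cite{cch,ccy}. Interior gradient estimates for
Euclidean graphs of maps that do not increase area are studied in
\cite{w3} for the minimal surface system, and in \cite{wan} for the flow
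of area decreasing maps.

Our proof of Theorem B follows the two-point method of Kruzhkov, in the
form developed by Andrews and Clutterbuck \cite{ac} for scalar equations.
The new ingredient is Lemma \ref{alg}, which makes the method work for
this system. Theorem C uses the relation between the Floer index, the
Lagrangian angle and the change of area of a disc under the flow. This
relation goes back to Thomas and Yau \cite{ty}, who used the index to
prove uniqueness of special Lagrangians; see also Joyce \cite{jo} and
Palmer and Woodward \cite{pw}. To pass from Theorem C to uniqueness we
rely on Seyfaddini's theorem \cite{se} that the spectral norm of a surface
is $C^0$ continuous.

\section{Gradient estimate}

In this section $f_t$ is a solution with smooth initial value
$f=f_0\in\D$. The constants $C,C_1,C_2$ depend only on the initial
metrics. We begin with the linear algebra in which the area preserving
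condition is used.

\begin{lem}\label{alg}
Let $0<\kappa\leq1$, $m\geq0$ and $a,b>0$, with $b\kappa^4\leq a$. On
$\R^4$ with coordinates $(X_1,X_2,Y_1,Y_2)$ consider the quadratic form
\[
Q=mY_1^2+aY_2^2-bX_2^2 .
\]
Let $\Pi,\Pi'$ be planes in the hyperplane $\{X_1=\kappa Y_1\}$, each the
graph of a linear map $X\mapsto Y$ of determinant one. Then there are
orthonormal bases $v_1,v_2$ of $\Pi$ and $v_1',v_2'$ of $\Pi'$ such that
\[
Q(v_1-v_1')+Q(v_2-v_2')\geq\min\{m,a\}.
\]
\end{lem}

\begin{proof}
Put $n=1+\kappa^2$. The hyperplane has the orthonormal basis
\[
u=\frac{(\kappa,0,1,0)}{\sqrt n},\quad
z=\frac{(0,1,0,\kappa)}{\sqrt n},\quad
w=\frac{(0,-\kappa,0,1)}{\sqrt n}.
\]
Both linear maps have first row $(1/\kappa,0)$. Their determinant is one,
so they send $(0,1)$ to $(0,\kappa)$, and $z\in\Pi\cap\Pi'$. Thus $\Pi$
has an orthonormal basis $z$, $u\cos\beta+w\sin\beta$, and $\Pi'$ has one
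of the same form with an angle $\beta'$. Set
$\sigma=\sin^2\beta+\sin^2\beta'\in[0,2]$.

The matrix of $nQ$ in the basis $u,z,w$ is
\[
\begin{pmatrix} m&0&0\\0&-D&E\\0&E&-B\end{pmatrix},\qquad
D=b-a\kappa^2,\quad B=b\kappa^2-a,\quad E=\kappa(a+b).
\]
One checks that
\begin{equation}\label{ident}
D+B=n(b-a),\qquad E^2-DB=n^2ab .
\end{equation}
Regard $Q$ as a bilinear form on $\Pi\times\Pi'$, and choose orthonormal
bases for which the numbers $-Q(v_i,v_i')$ are its singular values. Their
sum is at least the Hilbert--Schmidt norm of the form, which is at least
$n^{-1}\sqrt{D^2+E^2\sigma}$. Adding the traces of $Q$ on $\Pi$ and
$\Pi'$, we get
\[
n\sum_iQ(v_i-v_i')\geq
q(\sigma):=-2D+m(2-\sigma)-B\sigma+2\sqrt{D^2+E^2\sigma}.
\]
Since $q$ is concave, it suffices to estimate it at the endpoints. Clearly
$q(0)\geq2m\geq nm$. Next,
$B^2\leq\max\{a^2,b^2\kappa^4\}\leq\max\{a^2,ab\}$, so (\ref{ident}) gives
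\[
D^2+2E^2=n^2(a^2+b^2)-B^2\geq n^2\min\{b^2,\ a^2-ab+b^2\}.
\]
Hence $\sqrt{D^2+2E^2}\geq n(b-a/2)$, and
$q(2)\geq2n(b-a/2)-2n(b-a)=na$.
\end{proof}

Fix $t_*\in(0,1]$ such that, for $t\leq t_*$, the distances of $g_i(t)$
and $g_i(0)$ differ by a factor of at most two. Fix $R>0$ small compared
with the injectivity radii and curvature scales of these metrics. Suppose
two points of $\Sigma_i$ are at distance $d\in(0,R]$. Along the minimizing
geodesic from the second point to the first, take the positive parallel
orthonormal frame whose first vector is the unit tangent. For vectors
$\xi$ at the first point and $\xi'$ at the second, the first and second
variation formulas and (\ref{ricci}) give
\begin{equation}\label{dist}
\begin{split}
&\nabla d\,(\xi,\xi')=\xi_1-\xi_1',\qquad |\partial_td|\leq Cd,\\
&\Big|\nabla^2d\,\big((\xi,\xi'),(\xi,\xi')\big)
-\frac{(\xi_2-\xi_2')^2}{d}\Big|\leq Cd\,(|\xi|^2+|\xi'|^2).
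\end{split}
\end{equation}

For a pair of points $(x,y),(x',y')$ of $\Gamma_t$ we write
\[
s=d_{g_1(t)}(x,x'),\qquad r=d_{g_2(t)}(y,y').
\]
We shall bound $s$ from below in terms of $r$.

\begin{pro}\label{comp}
There is a constant $C_1>0$ with the following property. Let $T\leq t_*$
and let $h:[0,\infty)\times[0,T]\rightarrow[0,\infty)$ be $C^1$ and convex
in $r$, with $h(0,t)=0$. On the set $\{h>0\}$ assume that $h$ is $C^2$ in
$r$ and
\begin{gather}
h_r\leq1,\qquad 2rh_r^3\leq h,\label{h1}\\
h_t+C_1rh_r\leq\min\{h_{rr},\,h_r/r\}.\label{h2}
\end{gather}
Suppose $s\geq h(r,t)$ holds for all pairs when $t=0$, and for all pairs
with $r\geq R$ when $t\leq T$. Then it holds for all pairs and all
$t\leq T$.
\end{pro}

\begin{proof}
Let $N(t)$ be the supremum of $h(r,t)/s$ over pairs of distinct points.
As functions of $(x,x')$, $s$ and $r$ are the distances of two smooth
families of metrics on $\Sigma_1$, namely $g_1(t)$ and $f_t^*g_2(t)$.
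So $r/s$ is bounded, and $\log r$ and $\log s$ are Lipschitz in $t$,
uniformly in the pair. Also $h/r$ extends continuously to $r=0$. It
follows that $N$ is continuous. Since $N(0)\leq1$, it is enough to show
that $N\leq2$ on an interval $[0,T']$ implies $N\leq1$ there.

Suppose this fails. Parametrize the graphs by $F$ with $\partial_tF=H$,
and put
\[
Z(p,p',t)=\Phi(F(p,t),F(p',t),t),\qquad \Phi=s-h(r,t).
\]
For a small $\epsilon>0$, the function $Z+\epsilon(1+t)$ has a first zero
$(p,p',t)$, with $0<t\leq T'$. There $Z$ has a spatial minimum and
$\partial_tZ\leq-\epsilon$. Since $h>s$, we have $p\neq p'$ and $0<r<R$.
Put $\kappa=h_r$. Convexity gives
\[
0<s<h\leq r\kappa\leq r,
\]
so (\ref{dist}) applies to both $s$ and $r$. From $N\leq2$ and (\ref{h1})
we also have
\begin{equation}\label{small}
r\kappa^3\leq h/2\leq s .
\end{equation}

The parallel frames identify the tangent spaces of $M$ at the two points
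with $\R^4$. The tangent planes $\Pi,\Pi'$ of $\Gamma_t$ become graphs of
linear maps of determinant one. The derivatives of $Z$ in $p$ and in $p'$
vanish, which says that both planes lie in $\{X_1=\kappa Y_1\}$. By
(\ref{small}) we may apply Lemma \ref{alg} with
\[
m=h_{rr},\qquad a=\kappa/r,\qquad b=1/s .
\]
Let $V_i=(v_i,v_i')$ be formed from the resulting bases. Move the two
points along the geodesics of $\Gamma_t$ with velocities $v_i$ and $v_i'$.
The second derivative of $Z$ is non-negative, and summing over $i$ gives
\[
0\leq\sum_i\nabla^2\Phi(V_i,V_i)+\nabla\Phi\,(H(p),H(p')).
\]
By (\ref{dist}), $-\nabla^2\Phi(V_i,V_i)\geq Q(v_i-v_i')-C(s+r\kappa)$ and
$\partial_t\Phi\geq-h_t-C(s+r\kappa)$. As $s\leq r\kappa$, for a suitable
$C_1$ we obtain
\[
\partial_tZ=\partial_t\Phi+\nabla\Phi\,(H(p),H(p'))
\geq\min\{h_{rr},h_r/r\}-h_t-C_1rh_r\geq0 .
\]
This contradicts $\partial_tZ\leq-\epsilon$.
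\end{proof}

The pairs with $r\geq R$ are controlled by a standard barrier argument.

\begin{lem}\label{near}
For $t\leq t_*$, every point of $\Gamma_t$ is within distance $C_2\sqrt t$
of $\Gamma_0$ in the initial metric. Consequently, for every $\delta>0$,
\begin{equation}\label{init}
\sup_x d_{g_2(0)}(f_t(x),f(x))\leq\delta+2C_2L_f(\delta)\sqrt t .
\end{equation}
\end{lem}

\begin{proof}
Given $P\in M$, truncate the squared initial distance from $P$ to get a
smooth function $\psi$ with $\psi(P)=0$ and
$\psi\geq C^{-1}d(P,\cdot)^2$. Its Hessians for the metrics at times
$t\leq t_*$ are bounded independently of $P$. Along the flow
$(\partial_t-\Delta)\psi=-\mathrm{tr}_{\Gamma_t}\nabla^2\psi\geq-C$, so
$\min_{\Gamma_0}\psi\leq\min_{\Gamma_t}\psi+Ct$. Taking $P\in\Gamma_t$
proves the first claim. For the second, choose $(x_0,f(x_0))$ within
$C_2\sqrt t$ of $(x,f_t(x))$ and apply the definition of $L_f(\delta)$ to
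$x$ and $x_0$.
\end{proof}

We now set $\delta_0=R/8$ and
$c_0=\min\{t_*,\,C_1^{-1},\,R^2,\,R^2/(32C_2)^2\}$.

\begin{pro}\label{grad}
The estimate of Theorem B holds for $f\in\D$.
\end{pro}

\begin{proof}
Fix $0<T<T_f$. Put $\delta=\sqrt T/12\leq\delta_0$ and
$\epsilon=1/(8L_f(\delta))$. Let $P(\xi)=\xi^2/(1+\xi)$ for $\xi\geq0$ and
$P(\xi)=0$ for $\xi\leq0$. This is a convex $C^1$ function. In the
variables $\bar r=r/\delta$ and $\bar t=t/T\in[0,1]$ define
\[
k=P(\bar r+2\bar t-1)-P(2\bar t-1),\qquad
h=\epsilon\delta e^{-8\bar t}k .
\]
We verify the hypotheses of Proposition \ref{comp}. Primes denote
derivatives in $\bar r$. Everywhere $0\leq k'<1$ and
$0\leq\partial_{\bar t}k\leq2k'$. On $\{k>0\}$ the number
$\xi=\bar r+2\bar t-1$ is positive, $k''=2(1+\xi)^{-3}$, and
\begin{equation}\label{k}
\bar r\,(k')^2\leq4k .
\end{equation}
Indeed, if $\bar t\leq1/2$, then $k=P(\xi)$, $\bar r\leq1+\xi$ and
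$k'\leq2\xi/(1+\xi)$. If $\bar t\geq1/2$, then $k'$ is concave and
non-negative on $[0,\bar r]$, so $k\geq\bar rk'/2$. Now (\ref{k}) gives
$2rh_r^3\leq8\epsilon^2h\leq h$. Also $h_r\leq\epsilon$, so (\ref{h1})
holds.

Since $T=144\delta^2$ and $C_1T\leq1$, condition (\ref{h2}) follows from
\[
(2+\bar r)k'-8k\leq144\min\{k'',\,k'/\bar r\}.
\]
If $\bar r\geq2$, then $k\geq P(\bar r-1)\geq\bar r/4$, and the left side
is not positive. If $\bar r\leq2$, the left side is at most $4k'$. In this
case $\xi\leq3$ and $k''\geq1/32$, so the right side is at least
$144k'/32$. This proves (\ref{h2}).

At $t=0$ we have $h\leq\epsilon(r-\delta)_+\leq s$ by the definition of
$L_f(\delta)$. Next let $L_0=L_f(\delta_0)\leq L_f(\delta)$. By Lemma
\ref{near}, every pair at a time $t\leq T$ satisfies
\[
r\leq2\Big(2C_2\sqrt t+\frac R8+L_0\big(2s+2C_2\sqrt t\big)\Big)
\leq\frac R2+4L_0s .
\]
If $r\geq R$, this yields $s\geq r/(8L_0)\geq\epsilon r\geq h$.

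Therefore $s\geq h(r,T)$ for all pairs at time $T$. By convexity
$h(r,T)\geq\epsilon e^{-8}P'(1)r=\frac34\epsilon e^{-8}r$. So the
Lipschitz constant of $f_T$ is at most
$\frac{32}3e^8L_f(\delta)<32000L_f(\delta)$.
\end{proof}

\section{Long time existence}

Higher derivatives are controlled by the gradient. The proof is a version
of the blow up argument in \cite{w1}.

\begin{pro}\label{high}
Let $f_t$ be a solution on $[t_1,t_2]\subset[0,1]$ with
$|df_t|\leq\Lambda$, and let $\epsilon>0$. On $[t_1+\epsilon,t_2]$, each
derivative of $f_t$ is bounded in terms of its order, $\Lambda$,
$\epsilon$ and the initial metrics.
\end{pro}

\begin{proof}
The maps satisfy $\partial_tf=g^{ij}\nabla_i\nabla_jf$, where
$g=g_1+f^*g_2$ and $\nabla df$ is the Hessian for $g_1$ and $g_2$. This
system is uniformly parabolic with scalar principal part. A bound on the
second fundamental form $A$ bounds $\nabla df$ and $\partial_tf$, and
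hence a parabolic H\"older norm of $df$. The Schauder estimates then bound
all derivatives in the interior. So it suffices to bound $(t-t_1)|A|^2$.

Suppose the maximum of this quantity tends to infinity along a sequence of
solutions. Rescale parabolically at the maximum points so that $|A|=1$
there. By the preceding estimates, a subsequence converges smoothly to a
mean curvature flow $\Gamma_t$, $t\leq0$, of graphs of maps
$u(\cdot,t):\R^2\rightarrow\R^2$ with
\[
\det Du=1,\quad|Du|\leq\Lambda,\quad|A|^2\leq2,\quad
u(0,0)=0,\quad|A|(0,0)=1 .
\]
If $\lambda,\lambda^{-1}$ are the singular values of $Du$, the function
$\eta=*(\omega_1+\omega_2)$ equals $2/(\lambda+\lambda^{-1})$ and takes
values in $[1/\Lambda,1]$. By \cite[\S 2]{w1},
$(\partial_t-\Delta)\eta\geq\frac23\eta|A|^2$.

Let $\rho=(4\pi|t|)^{-1}\exp(-|X|^2/4|t|)$ for $X\in\R^4$. The area
element of the graph is at most $2\Lambda\,dx$, so
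$\int_{\Gamma_t}\rho\leq2\Lambda$. By the monotonicity formula
\cite{hu,eh1}, $\int_{\Gamma_t}\rho$ is non-increasing, with limit $1$ at
$t=0$, and
\[
\frac d{dt}\int_{\Gamma_t}(1-\eta)\rho
\leq-\frac2{3\Lambda}\int_{\Gamma_t}|A|^2\rho .
\]
The last integral is thus integrable over $(-\infty,-1]$, and there are
$t_j\rightarrow-\infty$ with
$|t_j|\int_{\Gamma_{t_j}}|A|^2\rho\rightarrow0$.

Consider the $\Lambda$-Lipschitz maps
$u_j(x)=|t_j|^{-1/2}u(|t_j|^{1/2}x,t_j)$. The values $u_j(0)$ are bounded,
because $\int_{\Gamma_{t_j}}\rho\geq1$. Hence $D^2u_j\rightarrow0$ in
$L^2_{loc}$. A subsequence converges to an affine map, locally uniformly
and in $W^{1,2}_{loc}$. By dominated convergence,
$\int_{\Gamma_{t_j}}\rho$ tends to the Gaussian area of a plane, which is
at most $1$. So $\int_{\Gamma_t}\rho\equiv1$, and
$\Gamma_t=\sqrt{-t}\,\Gamma_{-1}$ by the monotonicity formula. Since $|A|$
stays bounded as $t\rightarrow0$, it vanishes identically. This
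contradicts $|A|(0,0)=1$.
\end{proof}

\begin{pro}\label{exist}
For every $f\in\cD$ there is a solution with the properties in part 1 of
Theorem A. For $t<T_f$ it satisfies the estimate of Theorem B and
(\ref{init}).
\end{pro}

\begin{proof}
Take $f^j\in\D$ whose uniform distance $\epsilon_j$ from $f$ tends to
zero. Then $L_{f^j}(\delta)\leq L_f(\delta-2\epsilon_j)$ for large $j$, so
\begin{equation}\label{usc}
\limsup_{j\rightarrow\infty}L_{f^j}(\delta)\leq L_f(\delta)
\quad\mbox{for every }\delta>0 .
\end{equation}
Let $f^j_t$ be the solutions given by Theorem \ref{smooth}. By
Propositions \ref{grad} and \ref{high}, a subsequence converges smoothly
on compact subsets of $\Sigma_1\times(0,T_f)$. The limit maps $f_t$
satisfy $f_t^*\omega_2=\omega_1$. They are therefore coverings of degree
one, that is, diffeomorphisms, and they form a solution. Both estimates
pass to the limit by (\ref{usc}). Letting $t\rightarrow0$ and then
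$\delta\rightarrow0$ in (\ref{init}) shows that $f_t\rightarrow f$
uniformly. Finally, Theorem \ref{smooth}, applied from the time $T_f/2$,
extends the solution to $(0,\infty)$ and gives its convergence.
\end{proof}

If $d(f(x),f(x'))\leq Kd(x,x')^\alpha$ with $0<\alpha<1$, then
$L_f(\delta)\leq\max\{1,K^{1/\alpha}\delta^{1-1/\alpha}\}$. This gives the
rate stated after Theorem B. To see that it is attained, let $u_0$ be an
odd $C^\alpha$ function of period one with $u_0(x)=x^\alpha$ on $[0,1/4]$,
and let $f(x,y)=(x,y+u_0(x))$ on $\R^2/\mathbb Z^2$. The lifted graph of a
shear is the product of a line with the plane curve
$(\sqrt2x,u_0(x)/\sqrt2)$. Approximating by smooth odd shears, we obtain
$f_t(x,y)=(x,y+u(x,t))$, where $u$ is odd in $x$ and
\[
u_t=\frac{2u_{xx}}{4+u_x^2}.
\]
Let $v(w,t)$ be the solution of $v_t=2v_{ww}$ given by the heat kernel,
with $v(w,0)=\mathrm{sign}(w)|2w|^{1/\alpha}$. It is odd and increasing in
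$w$, and convex for $w\geq0$. There $v_t\geq2v_{ww}/(1+4v_w^2)$, which
says that the inverse function $\underline u(\cdot,t)$ is a subsolution of
the equation for $u$ on $x\geq0$. We have $\underline u(0,t)=0$ and
$\underline u(x,0)=x^\alpha/2$. By comparison, $u\geq\underline u$ on
$[0,1/4]$ for small $t$. Thus
\[
u_x(0,t)\geq1/v_w(0,t)=\mathrm{const}\cdot t^{-(1-\alpha)/(2\alpha)} .
\]

\section{Uniqueness}

We first recall the spectral norm of a closed surface $(\Sigma,\omega)$,
with the conventions of \cite[\S 1.1]{se}. A function $G$ on
$[0,1]\times\Sigma$ generates an isotopy $\phi^\tau$ by
$\iota_X\omega=dG$. A capped orbit $(z,u)$ is a closed orbit
$z(\tau)=\phi^\tau(y)$ together with a map $u$ of the disc with boundary
$z$. Its action is
\[
\mathcal A_G(z,u)=-\int_0^1G(\tau,z(\tau))\,d\tau-\int_u\omega .
\]
Let $\rho(G;1)$ be the spectral invariant of the unit class, and let
$\bar G$ generate the inverse isotopy. One defines
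$\gamma(G)=\rho(G;1)+\rho(\bar G;1)$, and $\|\phi\|_\gamma$ is the infimum
of $\gamma(G)$ over all $G$ with $\phi^1=\phi$.

The {\em winding interval} of $(z,u)$ is the set of total angles through
which $d\phi^\tau$, $0\leq\tau\leq1$, turns the nonzero vectors at $y$.
Angles are measured in a positive orthonormal frame that extends over $u$.
Call $(z,u)$ {\em positive} if this interval lies in $(0,2\pi)$, and
{\em negative} if it lies in $(-2\pi,0)$. For a non-degenerate orbit this
means that its Conley--Zehnder index is that of a maximum, respectively a
minimum, of a $C^2$-small Morse function; see the appendix of \cite{hwz}.
We use the following known facts.

\begin{enumerate}
\item[(S1)] $\gamma(G)$ is Lipschitz in $G$ for the uniform norm, vanishes
for $G=0$, and is invariant under symplectomorphisms. The function
$\|\cdot\|_\gamma$ satisfies the triangle inequality and vanishes only at
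the identity \cite{sc,oh1}.
\item[(S2)] If all fixed points of $\phi^1$ are non-degenerate, there are
a positive capped orbit $(z_+,u_+)$ and a negative one $(z_-,u_-)$ with
\[
\gamma(G)=\mathcal A_G(z_-,u_-)-\mathcal A_G(z_+,u_+).
\]
\item[(S3)] If Hamiltonian diffeomorphisms $\phi_j$ tend to the identity
uniformly, then $\|\phi_j\|_\gamma\rightarrow0$ \cite{se}.
\end{enumerate}

Property (S2) is non-degenerate spectrality with the degree recorded. By
definition $\rho(G;1)$ is a minimax of actions of the Floer generators in
the degree of the unit class. These are the negative capped orbits, and up
to homotopy of caps there are finitely many of them. Apply this also to
$-G(1-\tau,\cdot)$. It has the same spectral invariant as $\bar G$ by
homotopy invariance, and its orbits are those of $G$ run backwards.

Next we write the flow in terms of angles. Choose local unit vector fields
$E_i$ on $\Sigma_i$. Let $J_i$ be the rotation by $\pi/2$ and
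$\alpha_i=\langle\nabla E_i,J_iE_i\rangle$, so that
$d\alpha_i=-K_i\omega_i$. In the frames $E_i,J_iE_i$ write
$df=R_\theta P$, where $R_\theta$ is the rotation by $\theta$ and $P$ is
symmetric and positive definite. Then a solution satisfies
\begin{equation}\label{angle}
\omega_2(\partial_tf,df(\cdot))=\alpha_1-f^*\alpha_2-d\theta .
\end{equation}
This is the usual formula for the mean curvature form. To check the signs,
give $M$ the complex structure $J=(J_1,-J_2)$, with K\"ahler form
$\omega'=\omega_1-\omega_2$. If $e_1,e_2$ is a positive orthonormal frame
of the graph, then $e_1\wedge e_2=-ie^{-i\theta}E_1\wedge E_2$ in
$\Lambda^2_{\mathbb C}TM$. Differentiating in a tangent direction $\xi$
and using the symmetry of $\langle A(\cdot,\cdot),J\cdot\rangle$ gives
\[
(\alpha_1-f^*\alpha_2-d\theta)(\xi)
=\sum_j\langle\nabla_\xi e_j,Je_j\rangle=\omega'(\xi,H).
\]
As $H-(0,\partial_tf)$ is tangent to the Lagrangian graph, (\ref{angle})
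follows. Along a curve, the formula only requires frames along that curve
and its image.

Now let $f_t,\tf_t$ be solutions and $\phi_t=f_t\circ\tf_t^{-1}$. Suppose
$\phi_t^\tau$, $0\leq\tau\leq1$, are isotopies from the identity to
$\phi_t$ and $\ell_t:[0,1]\rightarrow\Sigma_2$ are curves, all smooth in
$t$. Let $S_t(\tau,\sigma)=\phi_t^\tau(\ell_t(\sigma))$, oriented by
$d\tau\wedge d\sigma$.

\begin{lem}\label{area}
(a) If the curves $\ell_t$ are closed and $W_t=S_t$, then
\[
\frac d{dt}\int_{W_t}\omega_2=c\int_{W_t}\omega_2 .
\]
(b) Suppose $\ell_t$ runs from a fixed point $y_-$ of $\phi_t$ to a fixed
point $y_+$, and the orbits $z_\pm$ of these points have caps $u_\pm$
depending smoothly on $t$. If $W_t=S_t+u_+-u_-$, then
\[
\frac d{dt}\int_{W_t}\omega_2=c\int_{W_t}\omega_2-\Theta_++\Theta_- ,
\]
where $\Theta_\pm$ belongs to the winding interval of $(z_\pm,u_\pm)$.
\end{lem}

\begin{proof}
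Put $k_t=\tf_t^{-1}\circ\ell_t$. In both cases
$\partial W_t=f_t\circ k_t-\tf_t\circ k_t$. The derivative of the area is
$\int_{W_t}\partial_t\omega_2+\int_{\partial W_t}\iota_V\omega_2$, where
$V$ is the velocity of the boundary. The two terms that contain
$\partial_tk_t$ cancel, because $f_t^*\omega_2=\tf_t^*\omega_2$. Thus
\[
\frac d{dt}\int_{W_t}\omega_2=\int_{W_t}(c-K_2)\omega_2
+\int_{k_t}\big[\omega_2(\partial_tf,df(\cdot))
-\omega_2(\partial_t\tf,d\tf(\cdot))\big].
\]
Fix $t$. The domain of $W_t$ is a cylinder in case (a). In case (b), with
the caps glued to the square, it is contractible. So we can choose a unit
vector field $E_2$ along $W_t$. Choose also $E_1$ along $k_t$, periodic in
case (a). Along $k_t$ write $df=R_\theta P$ and
$d\tf=R_{\tilde\theta}\tilde P$, using $E_2$ on the edges $\tau=1$ and
$\tau=0$ respectively. Put $\Theta(\sigma)=\theta-\tilde\theta$. By
(\ref{angle}) and Stokes' theorem, the last integral equals
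\[
-\int_{\partial W_t}\alpha_2-\Theta(1)+\Theta(0)
=\int_{W_t}K_2\omega_2-\Theta(1)+\Theta(0).
\]
The curvature terms cancel, and it remains to identify $\Theta$.

In our frames $d\phi_t=R_\Theta N$, where
$N=R_{\tilde\theta}P\tilde P^{-1}R_{-\tilde\theta}$. A product of two
symmetric positive definite matrices has positive real eigenvalues. Hence
for $v\neq0$ the angle $\angle(v,Nv)$ is well defined in $(-\pi,\pi)$, and
it vanishes for some $v$. Let $w(\sigma,v)$ be the total angle through
which $d\phi_t^\tau$ turns the vector with components $v$ at
$\ell_t(\sigma)$, measured against $E_2$. The continuous functions
$w(\sigma,v)$ and $\Theta(\sigma)+\angle(v,Nv)$ agree modulo $2\pi$. After
adding a constant multiple of $2\pi$ to $\theta$, they are equal. In case
(a), $w$ and $N$ are periodic in $\sigma$, so $\Theta(1)=\Theta(0)$. In
case (b), taking $v$ to be an eigenvector of $N$ shows that $\Theta(0)$
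and $\Theta(1)$ lie in the two winding intervals.
\end{proof}

Recall that the flux of a symplectic isotopy assigns to a loop the area
that it sweeps out. The flux is additive under composition, and an isotopy
of zero flux ends at a Hamiltonian diffeomorphism \cite[Chapter 10]{ms}.

The total area is constant under (\ref{ricci}), so Moser's argument gives
an isotopy $\mu_t$ with $\mu_0=\mathrm{id}$ and
$\mu_t^*\omega_2(t)=\omega_2(0)$. The maps $\psi_t=\mu_t^{-1}\phi_t\mu_t$
preserve $\omega_2(0)$. Given $t_0$ and a symplectic isotopy $\chi^\tau$
from the identity to $\psi_{t_0}$, we shall use
\begin{equation}\label{iso}
\phi_t^\tau=\mu_t\,\psi_{t_0+\tau(t-t_0)}\,\psi_{t_0}^{-1}\,
\chi^\tau\,\mu_t^{-1}.
\end{equation}
This isotopy preserves $\omega_2(t)$ and ends at $\phi_t$. By Lemma
\ref{area}(a),
\begin{equation}\label{flux}
\mathrm{Flux}(\phi_t^\tau)=e^{c(t-t_0)}\,\mathrm{Flux}(\chi^\tau).
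\end{equation}

\vskip 10pt \noindent {\bf Theorem C} {\it If $\phi_t$ is Hamiltonian for
one $t\in I$, then it is Hamiltonian for all $t\in I$, and
$e^{-ct}\|\phi_t\|_\gamma$ is non-increasing.}
\vskip 10pt

\begin{proof}
Suppose $\phi_{t_0}$ is Hamiltonian, and take $\chi^\tau$ to be a
Hamiltonian isotopy. By (\ref{flux}), the path
$t\mapsto\psi_t\psi_{t_0}^{-1}$ has zero flux on every subinterval, so it
is a Hamiltonian path. Hence each isotopy (\ref{iso}) is generated by a
function $G_t$ that is smooth in $t$. This proves the first claim. By
(S1), applied after conjugating by $\mu_t$, $\gamma(G_t)$ is locally
Lipschitz in $t$ and $\|\phi_t\|_\gamma$ is continuous.

Assume first that $\phi_t$ has only non-degenerate fixed points for almost
every $t$. Let $t_1$ be such a time at which $\gamma(G_t)$ is
differentiable. Near $t_1$, the fixed points form finitely many smooth
curves. The positive and negative capped orbits continue along them, since
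the index is locally constant. For each pair of a positive and a negative
one, form a chain $W_t$ as in Lemma \ref{area}(b). From
$\iota_X\omega_2=dG_t$ we get
$\int_{S_t}\omega_2=\int_{z_+}G_t\,d\tau-\int_{z_-}G_t\,d\tau$, and so
\[
\int_{W_t}\omega_2=\mathcal A_{G_t}(z_-,u_-)-\mathcal A_{G_t}(z_+,u_+).
\]
By (S2), at each $t$ near $t_1$ the number $\gamma(G_t)$ is the value of
one of these finitely many smooth functions. One of them agrees with
$\gamma(G_t)$ along a sequence of times $t\neq t_1$ tending to $t_1$, and
therefore has the same value and derivative at $t_1$. Since
$\Theta_+>0>\Theta_-$, the lemma gives
$\frac d{dt}\gamma(G_t)\leq c\gamma(G_t)$ at $t_1$. Thus
$e^{-ct}\gamma(G_t)$ is non-increasing.

In general, fix any $t_0\in I$ with $t_0<\sup I$. Choose functions
$q_1,\dots,q_n$ on $\Sigma_2$ whose differentials span every cotangent
space. For $a\in\R^n$ let $\zeta_a$ be the time one map of $\sum a_jq_j$
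with respect to $\omega_2(t_0)$. Let $f^a_t$, $t\geq t_0$, be the solution
that starts from $\zeta_a\circ f_{t_0}$. It depends smoothly on $a$. Put
$\phi^a_t=f_t^a\circ\tf_t^{-1}$.

The derivative of $\phi_t^a(y)$ in $a$ is onto for every $y$ when $a=0$
and $t=t_0$. By compactness this remains true for $|a|<\epsilon$ and
$t_0\leq t\leq t_0+\epsilon$, for some $\epsilon>0$. By parametric
transversality and Fubini's theorem, for almost every such $a$ the map
$\phi_t^a$ is non-degenerate for almost every such $t$. Apply the first
case to $\phi^a_t$, with $\mu_{t_0}^{-1}\zeta_{\tau a}\mu_{t_0}\chi^\tau$
in place of $\chi^\tau$, and let $a\rightarrow0$. By (S1),
$\gamma(G_t)\leq e^{c(t-t_0)}\gamma(G_{t_0})$ on $[t_0,t_0+\epsilon]$.
The number $\epsilon$ does not depend on $\chi^\tau$. Taking the infimum
over $\chi^\tau$, we find
\[
\|\phi_t\|_\gamma\leq e^{c(t-t_0)}\|\phi_{t_0}\|_\gamma,
\qquad t_0\leq t\leq t_0+\epsilon .
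\]
Since $t_0$ is arbitrary and $\|\phi_t\|_\gamma$ is continuous, the
theorem follows.
\end{proof}

\begin{pro}\label{unique}
Two solutions on $(0,T)$ with the same uniform limit as $t\rightarrow0$
are equal.
\end{pro}

\begin{proof}
We have $\sup_yd(\phi_t(y),y)=\sup_xd(f_t(x),\tf_t(x))\rightarrow0$. We
claim that $\phi_t$ is Hamiltonian. On the sphere every area preserving
diffeomorphism is Hamiltonian, by \cite{sma} and Moser's argument. So
assume the genus is positive.

Choose $t_0$ so small that, for $t\leq t_0$, short geodesics of $g_2(0)$
give a homotopy from the identity to $\phi_t$. Then $\psi_{t_0}$ is
homotopic to the identity, hence smoothly isotopic to it \cite{ee}. By
Moser's argument there is a symplectic isotopy $\chi^\tau$ ending at
$\psi_{t_0}$.

Since $\Sigma_2$ is aspherical, two homotopies from the identity to the
same map differ by an element of the center of $\pi_1(\Sigma_2)$. The
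center is trivial in genus at least two. On the torus each of its elements
is realized by a loop of translations, in coordinates where $\omega_2(0)$
is constant. We can thus choose $\chi^\tau$ so that (\ref{iso}) is
homotopic, with fixed ends, to the geodesic homotopy at $t=t_0$. By
continuity the same holds for all $t\in(0,t_0]$.

Let $\ell$ be a simple closed curve and $U$ an annular neighborhood of it.
For small $t$ the geodesic homotopy of $\ell$ stays in $U$. Then $\ell$
and $\phi_t(\ell)$ are embedded curves that separate the two ends of $U$.
By Stokes' theorem, the flux on $\ell$ is up to sign the difference of the
areas they cut off from one end. Its absolute value is at most the area of
$U$. As $U$ can be arbitrarily thin, this flux tends to zero with $t$. By
(\ref{flux}) it vanishes identically. Simple closed curves generate
$H_1(\Sigma_2)$, so the claim follows.

Now $\psi_t$ is Hamiltonian for $\omega_2(0)$ and tends to the identity
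uniformly. By (S3), $\|\phi_t\|_\gamma=\|\psi_t\|_\gamma\rightarrow0$.
Theorem C gives $\|\phi_t\|_\gamma=0$ for all $t$, and $\phi_t$ is the
identity by (S1).
\end{proof}

\section{Continuous dependence and the sphere case}

We can now complete the proofs of the statements in the introduction.

\vskip 10pt
\noindent{\em Proof of Theorems A and B.}
Propositions \ref{exist} and \ref{unique} give Theorem B and parts 1 and 2
of Theorem A. For part 3, let $f^j\rightarrow f$ in $\cD$. Inequality
(\ref{usc}) still holds. By Theorem B and Proposition \ref{high}, every
subsequence of the solutions $f^j_t$ has a further subsequence that
converges smoothly on compact subsets of $\Sigma_1\times(0,T_f)$. By
(\ref{init}) the limit has initial value $f$, so it is $f_t$ by
Proposition \ref{unique}. Hence the whole sequence converges.

Continuous dependence on smooth initial data, from the time $T_f/2$ on,
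extends the convergence to compact subsets of $\Sigma_1\times(0,\infty)$.
Finally, if $t_j\rightarrow0$, then (\ref{init}) and (\ref{usc}) show that
$f^j_{t_j}\rightarrow f$ uniformly. \hfill$\Box$

\vskip 10pt
\noindent{\em Proof of Corollary A.}
The metrics are now fixed, so $f_t\in\D$ for $t>0$. The map
$(f,t)\mapsto f_t$, $0\leq t\leq1$, is a homotopy from the identity to the
time one map in each of $\D$, $\Ho$ and $\cD$. The time one map is
continuous into $\D$. This proves the first statement.

On the unit sphere with metric $g$, we must show continuity at
$t=\infty$. Let $f$ range over a compact subset of $\Ho$. By Theorem A,
the maps at time one form a compact subset of $\D$, so $\eta$ has a
uniform positive lower bound at that time. The lower bound for $\eta$ in
\cite[\S 2]{w1} then gives $1-\eta\leq Ce^{-2t}$ for $t\geq1$, with $C$
independent of $f$. As $\eta=2/(\lambda+\lambda^{-1})$, this implies
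$|f_t^*g-g|\leq Ce^{-t}$.

Proposition \ref{high}, translated in time, bounds all derivatives of
$f_t$ uniformly for $t\geq2$. By interpolation,
$|\nabla(f_t^*g)|\leq Ce^{-t/2}$. The tensor $\nabla df_t$ is $df_t$
applied to the difference of the Levi-Civita connections of $f_t^*g$ and
$g$. Therefore $|\partial_tf_t|\leq Ce^{-t/2}$, and $f_t$ converges to a
rotation, uniformly over the compact set. Since $\Ho$ is metrizable, the
flow is continuous on $\Ho\times[0,\infty]$.

Rotations are stationary solutions. The inverse of a solution, and its
composition with rotations, are again solutions. The remaining assertions
thus follow from uniqueness. \hfill$\Box$

\end{document}
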